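# The sub-Riemannian heat kernel along abnormal geodesics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hamiltonian constructions of heat kernels give $e^{-d^2/4t}$ times a power of $t$. We show that this form fails along the generic abnormal geodesics of rank-two distributions, and we find what replaces it:
$$\log p_t=-\frac{d^2}{4t}-\sqrt{\frac{8\,d\,J}{3t}}+O\Big(\log\frac1t\Big),$$
where $J$ is an explicit invariant of the geodesic. The classical form therefore fails on every complete rank-two sub-Riemannian manifold of dimension at least four. Conversely, it holds up to powers of $t$, in any rank, whenever some minimizer violates the Goh condition. This includes all pairs of distinct points in step two.

## 1. Introduction

Let $M$ be a complete connected sub-Riemannian manifold of dimension $n$, with a smooth bracket-generating distribution $D$ and a smooth positive measure $\nu$. Let $\Delta=\operatorname{div}_\nu\nabla$, and let $p_t$ be the kernel of $e^{t\Delta}$. Fix $q_0\ne q_1$ and put $\ell=d(q_0,q_1)$.

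Following [BGG], Greiner [G] constructed the heat kernel of the CR sphere from a Hamilton–Jacobi equation and transport equations, and obtained its small-time behaviour by stationary phase. He suggested that this formalism should work for subelliptic operators in general. The main difficulty is the presence of abnormal minimizers, which need not be projections of the Hamiltonian flow [M].

### Previous results

- For all pairs of points, $4t\log p_t\to-\ell^2$ (Léandre [L]), and $p_t\le t^{-C}e^{-\ell^2/4t}$ for small $t$ (see [St]).
- Off the cut locus and away from abnormal minimizers, $p_t\sim ct^{-n/2}e^{-\ell^2/4t}$ (Ben Arous [BA]).
- If no minimizer contains an abnormal segment, then $ct^{-n/2}\le e^{\ell^2/4t}p_t\le Ct^{-n+1/2}$ (Barilari–Boscain–Neel [BBN]). Full expansions and uniform versions, again under nondegeneracy hypotheses, are in [IT] and [NS].
- With abnormal minimizers, precise asymptotics are known for particular step-two groups through explicit formulas; see Li–Mao–Zhang [LMZ]. In general one has localization and concentration of the bridge (Bailleul–Norris [BN]).

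The abnormal case is called "an extremely difficult problem" in [BBN]. To my knowledge, the term following Léandre's was not known even for the flat Martinet structure or the Engel group.

### New results

Let $\gamma:[0,\ell]\to M$ be a unit-speed minimizer from $q_0$ to $q_1$. Put $D^2=D+[D,D]$ and $D^3=D^2+[D,D^2]$.

An *abnormal lift* of $\gamma$ is a nonzero solution $\lambda(s)\in T^*_{\gamma(s)}M$ of the adjoint equation that annihilates $D$. The *corank* of $\gamma$ is the dimension of the space spanned by these lifts. A lift is *Goh* if it annihilates $D^2$. In rank two, a lift is *regular* if $\lambda(s)\in(D^2)^\perp\setminus(D^3)^\perp$ for all $s$ [LS].

Given a regular lift, take an orthonormal frame $X,Y$ with $X=\dot\gamma$ on $\gamma$, and set
$$a(s)=\tfrac12\big\langle\lambda(s),[Y,[Y,X]]\big\rangle .$$
This does not depend on the frame. Differentiating the Goh condition gives $\langle\lambda,[X,[X,Y]]\rangle=0$, so $a$ never vanishes. Scale $\lambda$ so that $a>0$ and $\max_{[0,\ell]}a=1$, and define
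$$J=\int_0^\ell\sqrt{a(s)}\,ds .$$
We call $\gamma$ *non-conjugate* if its second variation (2.2) is positive definite. This is automatic for short arcs, and for all arcs when $n=3$.

**Theorem 1.** *Let $D$ have rank two. Suppose that $\gamma$ is the unique minimizer from $q_0$ to $q_1$, has a regular abnormal lift, and is non-conjugate. If $\gamma$ has corank one, then as $t\to0$*
$$\log p_t(q_0,q_1)=-\frac{\ell^2}{4t}-\sqrt{\frac{8\,\ell J}{3t}}+O\Big(\log\frac1t\Big).\tag{1.1}$$
*For arbitrary corank, (1.1) holds with $\le$ in place of $=$.*

There is no assumption on the dimension, the step, the metric or the measure, and $\gamma$ may be strictly abnormal.

The hypotheses describe the generic situation. For a generic rank-two distribution, every nonconstant abnormal curve has corank one and is regular on an open set of times of full measure. Generic structures of higher rank have no nonconstant abnormal minimizers [CJT]. Short regular arcs are unique minimizers [LS].

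**Examples.** Let $Y=\partial_y$, and let $X$ be one of
$$\partial_x+y^2\partial_{z_1},\qquad \partial_x+y^2\partial_{z_1}+y\partial_{z_2},\qquad \partial_x+y^2\partial_{z_1}+y\partial_{z_2}+xy\partial_{z_3}.$$
These are the Martinet space and the Engel and Cartan groups. Every segment of the $x$-axis satisfies the hypotheses, with $a\equiv1$. In all three cases
$$p_t\big(0,(\ell,0,\dots,0)\big)=t^{O(1)}\exp\Big(-\frac{\ell^2}{4t}-\sqrt{\frac83}\,\frac{\ell}{\sqrt t}\Big).$$

**Corollary 2.** *If $D$ has rank two and $n\ge4$, every nonempty open subset of $M$ contains points $q_0\neq q_1$ such that $p_t(q_0,q_1)\le\exp(-\ell^2/4t-c/\sqrt t)$ for some $c>0$ and all small $t$.*

At such points $p_t$ is not comparable to $t^{\alpha}|\log t|^{\beta}e^{-E/t}$ for any constants $\alpha,\beta,E$, since Léandre's theorem would force $E=\ell^2/4$. These are the leading terms produced by Laplace's method, even for degenerate analytic phases. In this precise sense Greiner's scheme does not extend to general sub-Laplacians.

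The obstruction can only come from Goh geodesics.

**Theorem 3.** *Let $D$ have any rank. Suppose that some minimizer from $q_0$ to $q_1$, of corank $k\ge0$, has no Goh lift. Then for small $t$*
$$p_t(q_0,q_1)\ge c\,t^{-(n+k)/2}e^{-\ell^2/4t}.$$
*Hence $\log p_t(q_0,q_1)=-\ell^2/4t+O(\log\frac1t)$. If $D^2=TM$, this holds for all $q_0\ne q_1$.*

The exponent is attained, with $k=1$, along the first factor of $\mathbb R\times\mathbb H^1$.

We do not determine the power of $t$ in (1.1), nor the asymptotics along Goh geodesics that fail the hypotheses of Theorem 1.

### The mechanism

Throughout the paper we put
$$\varepsilon^2=\frac{2t}{\ell},\qquad S=4\sqrt{J/3}.$$
The diffusion with generator $\frac{\varepsilon^2}2\Delta$ has density $p_t$ at time $\ell$, and
$$\frac{\ell^2}{4t}=\frac{\ell}{2\varepsilon^2},\qquad \sqrt{\frac{8\ell J}{3t}}=\frac S\varepsilon=\min_{H>0}\Big(\frac JH+\frac{4H}{3\varepsilon^2}\Big).\tag{1.2}$$

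Here is the heuristic picture. Near $\gamma$ there is a coordinate satisfying $dz_1\approx a\,y^2dx$, where $y$ is the transverse horizontal displacement. Noise pushes $z_1$ upwards, so the path can reach $q_1$ only by running backwards for a while. The cheapest way is one small loop, placed where $a$ is largest. This is the Euler elastica familiar from the Martinet sphere [ABCK].

A loop of height $H$ costs $2H/\varepsilon^2$ and lowers $z_1$ by $H^3/3$. Confining $y$ elsewhere so that $\int ay^2=H^3/3$ costs $3\varepsilon^2J^2/8H^3$. The minimum of the sum is $S/\varepsilon$. In the flat case the loop corresponds to Bender–Wu tunnelling for the quartic oscillator [BW]. The proofs below do not rely on this picture.

## 2. A normal form

Assume that $\gamma$ has a regular lift. Then $\gamma$ is a smooth embedded arc, and it extends with its lift slightly beyond $[0,\ell]$ [LS].

Take a hypersurface $\Sigma$ containing the extended arc and transverse to $D$. Solve the non-characteristic problem $|\nabla y|=1$, $y|_\Sigma=0$. Put $Y=\nabla y$, and let $X$ be the unit horizontal field orthogonal to $Y$ with $X=\dot\gamma$ on $\gamma$. Then $Xy=0$.

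Choose coordinates $(x,z)\in\mathbb R\times\mathbb R^{n-2}$ on $\Sigma$ with $X|_\Sigma=\partial_x$ and $\gamma(s)=(s,0)$. Extend them to be constant along $Y$. In these *adapted coordinates*,
$$Y=\partial_y,\qquad X=(1+y\beta)\,\partial_x+y\sum_{j=1}^{n-2}F_j\,\partial_{z_j},\tag{2.1}$$
with smooth $\beta$ and $F_j$. We write $O_k$ for a smooth function that is $O((|y|+|z|)^k)$. The field $X$ preserves each class $O_k$.

Let $b(s)=F(s,0,0)$. By the adjoint equation, the abnormal lifts are the nonzero constant covectors $\sum\lambda_jdz_j$ with $\sum\lambda_jb_j\equiv0$. After a linear change of $z$ we have $\lambda=dz_1$, and then
$$F_1=a(x)\,y+c(x)\cdot z+O_2 .$$
Corank one means that $b_2,\dots,b_{n-2}$ are linearly independent functions on $[0,\ell]$.

The second variation of $z_1$ under a displacement $y=v(x)$ is
$$Q(v)=\int_0^\ell\big(av^2+v\,c\cdot w\big)\,ds,\qquad w(s)=\int_0^s v\,b .\tag{2.2}$$
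*Non-conjugate* means that, in some adapted coordinates, $Q(v)>0$ for every nonzero $v\in L^2$ with $w(\ell)=0$. This is the usual condition for abnormal geodesics, compare [AS1]. It holds for short arcs, because the second term is $O(\ell\|v\|_2^2)$. It holds when $n=3$, because then $b=0$.

**Lemma 4.** *If $\gamma$ is non-conjugate, there are adapted coordinates in which*
$$F_1=a(x)\,y+O_2.\tag{2.3}$$

*Proof.* The form $Q$ is coercive plus compact. By weak compactness there is $N$ such that $Q(v)+N|w(\ell)|^2$ is coercive on all of $L^2$. Solve backwards the Riccati equation
$$\dot P=a\,kk^{T},\qquad k=\frac{c+2Pb}{2a},\qquad P(\ell)=NI .$$
On any interval $[s,\ell]$ of existence, and for $\dot w=vb$,
$$\int_s^\ell(av^2+v\,c\cdot w)+N|w(\ell)|^2=w(s)\cdot P(s)w(s)+\int_s^\ell a\,(v+k\cdot w)^2 .$$
Thus $z\cdot P(s)z$ is the minimum of the left side subject to $w(s)=z$. By coercivity it lies between $-C|z|^2$ and $N|z|^2$, uniformly in $s$. So $P$ exists on a neighbourhood of $[0,\ell]$.

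The function $\zeta=z_1+z\cdot P(x)z$ satisfies
$$Y\zeta=0,\qquad X\zeta=a\,(y+k\cdot z)^2+O_3 .$$
Construct new adapted coordinates from $\Sigma'=\{y+k(x)\cdot z=0\}$, taking $z_1'=\zeta$ on the slice $\{x'=y'=0\}$. The two frames agree on $\gamma$, and $y'=y+k\cdot z+O_2$. Hence $X'\zeta=a\,y'^2+O_3$ and $Y'\zeta=O_3$.

Integrating along $X'$ in $\Sigma'$, and then along $Y'$, gives $z_1'-\zeta=O_3$. Therefore $y'F_1'=X'z_1'=a\,y'^2+O_3$. ∎

We fix such coordinates on a neighbourhood of the closure of a box $\Omega\supset\gamma([0,\ell])$, on which $a$ is bounded below.

## 3. The upper bound in Theorem 1

Let $q_s=(x_s,y_s,z_s)$ be the diffusion with generator $\frac{\varepsilon^2}2\Delta$ started at $q_0$. Call $\eta=\sqrt{a(x)}\,|y|$ the *height*. We shall choose large constants $K$ and then $K_1$, then a small constant $L_0$, and finally let $\varepsilon\to0$. Put
$$U=\Omega\cap\{\eta<L_0/2\},\qquad \mathcal E=\{q_s\in U\text{ for all }s\le\ell,\ |q_\ell-q_1|\le\varepsilon^4\}.$$
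The symbols $q_0,q_1$ always denote the two fixed points.

**Proposition 5.** $\ \mathbb P(\mathcal E)\le\varepsilon^{-C}\exp(-\ell/2\varepsilon^2-S/\varepsilon)$.

The idea is to use a different approximate solution of the Hamilton–Jacobi equation for each value of the maximal height. Its turning point is placed just above that height.

Let $L_{(j)}=J\varepsilon/S+j\varepsilon^2$ for $j\ge0$. Let $\mathcal E_j$ be the part of $\mathcal E$ on which $j$ is the least index with $\max_s\eta(q_s)\le L_{(j)}$. At most $\varepsilon^{-2}$ of these events are nonempty. Fix one and write $L=L_{(j)}$. Then $\varepsilon\le CL$ and $L\le L_0$.

### Step 1. Confining $x$ and $z$

Let
$$\mathcal R=\{-KL\le x\le\ell+KL,\ \eta\le L,\ |z|\le KL\},$$
which lies in $\Omega$ if $L_0$ is small. For this step, stop the process when it leaves $\Omega\cap\{\eta\le L\}$.

The process $z$ has drift $O(\varepsilon^2L)$ and quadratic variation $O(\varepsilon^2L^2)$. So $|z|$ reaches $KL$ with probability at most $Ce^{-cK^2/\varepsilon^2}$.

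The process $x$ has drift $O(\varepsilon^2)$ and quadratic variation at most $\varepsilon^2\ell(1+CL)$. Let $N$ be the integral, against its martingale part, of the sign that equals $-1$ before $x$ first hits $-KL$ and $+1$ afterwards. If this hitting occurs on $\mathcal E_j$, then $N_\ell\ge\ell+2KL-C\varepsilon^2$. The martingale $\exp(N/\varepsilon^2-\langle N\rangle/2\varepsilon^4)$ bounds the probability of this by
$$\exp\big(-\ell/2\varepsilon^2-(2K-C)L/\varepsilon^2\big).$$
Hitting $\ell+KL$ is treated in the same way, with the opposite signs.

Fix $K$ so large that all three bounds are at most $C\exp(-\ell/2\varepsilon^2-S/\varepsilon)$. It remains to bound the probability of
$$\mathcal E_j'=\mathcal E_j\cap\{q_s\in\mathcal R\text{ for all }s\le\ell\}.$$

### Step 2. Two profiles

Put $\delta=K_1L$, which is at most $\frac12$ if $L_0$ is small. For $|r|<1$ write $w=1-r^2$, and define
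$$\phi_0=2r\sqrt w,\qquad g(w)=\frac{w^2}{w^{3/2}+\delta},\qquad \phi_-=2r\,g(w),\qquad \phi_+=\frac{r^2}{r^2+\delta}\,\phi_- .$$
Direct computation gives
$$0\le g'\le\frac{2w}{w^{3/2}+\delta},\qquad w-g^2\ge\frac{\delta w}{w^{3/2}+\delta},\qquad 1-2r^2-\delta\le g\le1 .$$
With $\theta=1-\delta$, it follows that $|\phi_\pm|\le2|r|$, that $|\phi_\pm'|\le C/\delta$, and that
$$\phi_0^2-\phi_-^2\ge2\delta r^2g',\qquad 2-\theta\phi_-'\le4(r^2+\delta+r^2g'),\tag{3.1}$$
$$\phi_0^2-\phi_+^2\ge2\delta w\,\mathbf 1_{\{r^2\ge\delta\}},\qquad \phi_+'\le3.\tag{3.2}$$

Let $\Phi_\pm(r)=\int_0^r\phi_\pm$. We have $\int_0^1\phi_0=\frac23$. Each of $\int_0^1(\phi_0-\phi_-)$ and $\int_0^1(\phi_--\phi_+)$ is at most $\delta\log(1+1/\delta)$. Hence
$$0\le\Phi_\pm(r)\le r^2,\qquad \Phi_\pm(r)\ge\tfrac23-2(1-|r|)-2\delta\log(1+1/\delta).\tag{3.3}$$

### Step 3. Hamilton–Jacobi inequalities

Set $H=L/\theta$, $\mu=2/H^2$ and $h=\varepsilon^2/H=O(L)$. Define
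$$y_*=\frac{\beta(x,0,z)}{2\theta\mu\,a(x)}-\frac{F_1(x,0,z)}{2a(x)},\qquad r=\frac{\sqrt{a(x)}\,(y-y_*)}{H}.$$
In this step all estimates are on $\mathcal R$. The implied constants may depend on $K$ but not on $K_1$.

By (2.3), the functions $y_*$, $Xy_*$ and $X^2y_*$ are $O(L^2)$. Consequently
$$\big||r|-\eta/H\big|\le CL,\qquad |Xr|+|X^2r|\le C(|r|+L),\qquad Yr=\sqrt a/H .$$
Since $\eta/H\le1-K_1L$, we have $|r|<1$ on $\mathcal R$ when $K_1$ is large. We may therefore define
$$\Psi_\pm=x-\theta\mu z_1+h\int_0^x\sqrt a\ \pm\ \frac{L}{\sqrt{a(x)}}\,\Phi_\pm(r).$$

Use $F_1=F_1(x,0,z)+ay+O(L|y|)$ and complete the square:
$$X(x-\theta\mu z_1)=1-\theta\mu a\,(y^2-2yy_*)+O(y^2/L)=1-2\theta r^2+O(Lr^2+L^2).$$
Adding the other two terms of $\Psi_\pm$ gives
$$X\Psi_\pm=1-2\theta r^2+h\sqrt a+O(Lr^2+L^2),\qquad Y\Psi_\pm=\pm\theta\phi_\pm .$$
Also $X^2\Psi_\pm=O(1)$, because $X^2z_1=O_2$ and $L|\phi'_\pm|\le C$. The first-order part of $\Delta$ is horizontal, so
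$$\varepsilon^2\Delta\Psi_\pm=\pm\theta h\sqrt a\,\phi_\pm'+O(L^2).$$

Put $\mathcal H_\pm=|\nabla\Psi_\pm|^2+\varepsilon^2\Delta\Psi_\pm-1$. The identity $1-(1-2\theta r^2)^2=\theta^2\phi_0^2+4\theta\delta r^2$ now yields
$$\mathcal H_\pm=-\theta^2(\phi_0^2-\phi_\pm^2)-4\theta\delta r^2+h\sqrt a\,(2\pm\theta\phi'_\pm)+O(Lr^2+L^2).$$
By (3.1),
$$\mathcal H_-\le-(\delta/2-CL)\,r^2(1+g')+CL(\delta+L).$$
By (3.2), $\mathcal H_+\le CL$ everywhere, and $\mathcal H_+\le CL-\delta/2$ where $r^2\ge\delta$. Fix $K_1$ large. We obtain, with $C_1$ depending on $K_1$,
$$\mathcal H_-\le C_1L^2,\qquad \mathcal H_+\le C_1\mathbf 1_{\{r^2<\delta\}}.\tag{3.4}$$

### Step 4. The probability estimate

Let $\Gamma$ denote any factor of the form $C\exp\big(CL^2\log(1/L)/\varepsilon^2\big)$, with $C$ independent of $L_0$. Let $\sigma$ be the minimum of $\ell$ and the exit time from $\mathcal R$. Put
$$G_\pm(s)=\exp\Big(\varepsilon^{-2}\big[\Psi_\pm(q_s)-\tfrac s2(1+C_1L^2)\big]\Big).$$
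Then $G_\pm(0)\le\Gamma$. By Itô's formula, the drift of $G_\pm$ before $\sigma$ is $(\mathcal H_\pm-C_1L^2)G_\pm/2\varepsilon^2$.

By (3.4), $G_-(s\wedge\sigma)$ is a supermartingale. The drift of $G_+$ can be positive only where $r^2<\delta$, and there $G_+\le\Gamma G_-$ by (3.3). Hence, for every stopping time $\tau$,
$$\mathbb E\,G_+(\tau\wedge\sigma)\le\Gamma+\varepsilon^{-2}\Gamma\int_0^\ell\mathbb E\,G_-(s\wedge\sigma)\,ds\le\varepsilon^{-2}\Gamma .\tag{3.5}$$

On $\mathcal E_j'$ we have $\sigma=\ell$ and $\Psi_-(q_\ell)\ge\ell+\varepsilon^2J/L-CL^2$. Thus
$$G_-(\sigma)\ge\Gamma^{-1}\exp(\ell/2\varepsilon^2+J/L)\quad\text{on }\mathcal E_j'.\tag{3.6}$$
If $j=0$, then $J/L=S/\varepsilon$ and $\Gamma\le\varepsilon^{-C}$. The required bound follows from $\mathbb E\,G_-(\sigma)\le\Gamma$.

If $j\ge1$, let $\tau$ be the first time at which $\eta=L-\varepsilon^2$. Then $\tau\le\sigma$ on $\mathcal E'_j$. On the event $\{\tau\le\sigma\}$ we have $|r|\ge1-CL$ and $a\le1+CL$ at time $\tau$. So (3.3) gives
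$$G_-(\tau)\le\Gamma e^{-4L/3\varepsilon^2}G_+(\tau).$$
Optional stopping and (3.5) give
$$\mathbb E[G_-(\sigma);\tau\le\sigma]\le\mathbb E[G_-(\tau);\tau\le\sigma]\le\varepsilon^{-2}\Gamma e^{-4L/3\varepsilon^2}.$$
Together with (3.6), this yields
$$\mathbb P(\mathcal E_j')\le C\varepsilon^{-2}\exp\Big(-\frac{\ell}{2\varepsilon^2}-\frac JL-\frac{4L}{3\varepsilon^2}+\frac{CL^2\log(1/L)}{\varepsilon^2}\Big).$$

If $L\le S\varepsilon$, the last term is $O(|\log\varepsilon|)$, and we apply (1.2). If $L>S\varepsilon$, the last two terms sum to at most $-L/\varepsilon^2\le-S/\varepsilon$, provided $L_0$ is small. Summing over $j$ proves Proposition 5. ∎

### From probability to density

Let $p^U$ be the Dirichlet heat kernel of $U$. We use two published facts.

First, [BN, Theorem 1.1(b)] states that
$$\limsup_{t\to0}4t\log(p_t-p_t^U)(q_0,q_1)\le-\inf_{q\notin U}\big(d(q_0,q)+d(q,q_1)\big)^2 .$$
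The right side is less than $-\ell^2$, because $M$ is complete and $\gamma$ is the unique minimizer. So it suffices to bound $p^U_t$.

Second, local doubling [NSW] and the Poincaré inequality [Je] imply the local parabolic Harnack inequality [St]. With $\rho=t^3$, it gives
$$p_t^U(q_0,q_1)\le C\,p^U_{t+\rho^2}(q_0,q)\qquad\text{for }d(q,q_1)<\rho .$$
This ball has measure at least $\rho^C$ and coordinate diameter $O(t^3)=o(\varepsilon^4)$. Average over it and apply Proposition 5 at time $t+t^6$. The change of time alters the exponent by $O(1)$. This proves the upper bound in Theorem 1, for any corank.

## 4. A criterion for lower bounds

We perturb the driving path in finitely many directions, in the spirit of [L] and [BL].

In this section $D$ has any rank. Let $\Omega$ be a chart containing $\gamma$, in which $\Delta=\sum_i(X_i^2+\kappa_iX_i)$. Extend the coefficients to $\mathbb R^n$ so that they are bounded with all their derivatives. For a Brownian motion $W$ and an adapted control $u$, let $q$ start at $q_0$ and solve
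$$dq=\sum_iX_i(q)\circ d\omega_i,\qquad d\omega=u\,ds+\varepsilon\,dW .$$
Define, with all integrals over $[0,\ell]$,
$$\Lambda=\frac1{2\varepsilon^2}\int|u|^2ds+\frac1\varepsilon\int u\cdot dW-\frac12\int\kappa(q)\cdot d\omega+\frac{\varepsilon^2}8\int|\kappa(q)|^2ds .$$

Each of our controls is a bounded deterministic function, plus possibly a Gaussian process of bounded variance. Novikov's condition then holds on short time intervals. Girsanov's theorem gives, for Borel sets $B\subset\Omega$,
$$\int_Bp_t(q_0,\cdot)\,d\nu\ \ge\ \mathbb E\big[e^{-\Lambda};\ q_\ell\in B,\ q([0,\ell])\subset\Omega\big].\tag{4.1}$$

**Lemma 6.** *Let $u^\xi$, for $\xi\in\mathbb R^n$ with $|\xi|\le R$, be such controls, with $q^\xi_\ell$ and $\Lambda(\xi)$ almost surely smooth in $\xi$. Let $A$ be an invertible matrix, and put $\Theta(\xi)=A^{-1}(q_\ell^\xi-q_1)$. Suppose that with probability at least $\frac12$:*

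1. *$|\Theta(0)|\le R/4$, and $\|D\Theta-I\|\le\frac12$ for $|\xi|\le R$;*
2. *all the paths $q^\xi$ stay in $\Omega$;*
3. *$\Lambda\le\Lambda_0$ at every zero of $\Theta$.*

*Then $p_t(q_0,q_1)\ge cR^{-n}|\det A|^{-1}e^{-\Lambda_0}$, where $c>0$ depends only on $n$ and the density of $\nu$ at $q_1$.*

*Proof.* On this event, $\xi\mapsto\xi-\Theta(\xi)$ is a contraction of the ball of radius $R/2$. So $\Theta$ has a zero $\xi^*$ there. For small $\rho$, we have $|\Theta|<\rho$ on the ball of radius $\rho/2$ about $\xi^*$.

Apply (4.1) to $B=q_1+A\{|v|<\rho\}$ and average over $|\xi|\le R$. Divide by $\rho^n$, let $\rho\to0$, and use Fatou's lemma and the continuity of $p_t$ and $\Lambda$. ∎

**Notation.** Let $V(s,\xi)$ be random and $\rho=\rho_\varepsilon(s)$ deterministic. We write $V=\mathcal O(\rho)$ if, for all $p<\infty$, all multi-indices $\alpha$ and all $R$,
$$\|\partial_\xi^\alpha V(s,\xi)\|_{L^p(\mathbb P)}\le C\rho(s)\qquad(|\xi|\le R,\ \varepsilon\text{ small}).$$
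These bounds multiply, by Hölder's inequality. By Sobolev embedding in $\xi$, they also bound the moments of $\sup_{|\xi|\le R}|\partial^\alpha_\xi V|$. The norms $\|\cdot\|_1$ and $\|\cdot\|_2$ refer to the variable $s\in[0,\ell]$.

## 5. The lower bound in Theorem 1

Use the coordinates of Lemma 4, and extend $\beta$ and $F$ to $\mathbb R^n$ by a cutoff. Notation introduced in Section 3 is no longer in force. Put
$$H=\tfrac12\sqrt{3J}\,\varepsilon,\qquad \mu=2/H^2,\qquad k(s)=2\sqrt{a(s)}/H .$$
This value of $H$ attains the minimum in (1.2).

### The three ingredients

**Confined noise.** Let $dZ=-kZ\,ds+\varepsilon\,dW_2$ with $Z_0=0$. This Gaussian process has covariance $O(\varepsilon^3e^{-c|s-s'|/\varepsilon})$. Hence, for deterministic $\varphi$,
$$Z=\mathcal O(\varepsilon^{3/2}),\qquad \int\varphi Z\,ds=\mathcal O(\varepsilon^2\|\varphi\|_2),\qquad \int aZ^2ds=\frac{H^3}3+\mathcal O(\varepsilon^{7/2}).\tag{5.1}$$
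In the last statement, the variance is $O(\varepsilon^7)$. The mean is found by multiplying $\frac d{ds}\mathbb EZ^2=\varepsilon^2-2k\,\mathbb EZ^2$ by $a/2k$ and integrating. It equals $\varepsilon^2HJ/4+O(\varepsilon^4)$, and $\varepsilon^2HJ/4=H^3/3$.

**The loop.** Choose $s_0\in(0,\ell)$ within $O(\varepsilon|\log\varepsilon|)$ of a maximum point of $a$ on $[0,\ell]$, and at distance at least $3H|\log\varepsilon|$ from both ends. Put
$$f(s)=H\operatorname{sech}\frac{2(s-s_0)}H,\qquad \chi=1-\mu f^2 .$$
Within distance $\varepsilon$ of either end, $f$ and $\dot f$ are $O(\varepsilon^6)$. We have $\ddot f=2\mu f\chi$ and, up to errors $O(\varepsilon^6)$,
$$\int f^2=H^3,\qquad \mu\int f^4=\tfrac43H^3,\qquad \int f^2\chi=-\tfrac13H^3,\qquad \int\dot f^2=\tfrac43H.\tag{5.2}$$

**Corrections.** Since the corank is one, there are $\varphi_2,\dots,\varphi_{n-2}\in C_c^\infty(0,\ell)$ with $\int\varphi_ib_j=\delta_{ij}$ for $2\le i,j\le n-2$. Let $\psi(s)=(1-(\ell-s)/\varepsilon)_+$. For $\xi\in\mathbb R^n$ put
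$$g=\varepsilon\xi_1-(1+\varepsilon^{1/2}\xi_3)\,\mu f^2,\qquad e=-f(0)+\varepsilon^{3/2}\xi_2\,\psi+\varepsilon^2\sum_{j=2}^{n-2}\xi_{j+2}\,\varphi_j .$$
For bounded $\xi$, these functions and their $\xi$-derivatives satisfy
$$\begin{gathered}|g|\le C,\quad \|g\|_1\le C\varepsilon,\quad |e|\le C\varepsilon^{3/2},\quad \|e\|_2\le C\varepsilon^2,\\ \|\dot e\|_2\le C\varepsilon,\quad \|ef\|_1\le C\varepsilon^4,\quad \|\dot e\dot f\|_1\le C\varepsilon^3.\end{gathered}\tag{5.3}$$

We use the controls
$$u_1=1+g,\qquad u_2=\dot f+\dot e-kZ .$$
By (2.1), we then have exactly $y=\omega_2=Z+f+e$.

### The endpoint

Let $m=f+\varepsilon^{3/2}$. Then $y=\mathcal O(m)$, $m\le C\varepsilon$, and $\|m\|_1+\|m\|_2\le C\varepsilon^{3/2}$. If an adapted process $T$ is $\mathcal O(\rho)$, the Minkowski and Burkholder inequalities give
$$\int_0^sT\,d\omega_1=\mathcal O(\|\rho\|_1+\varepsilon\|\rho\|_2).\tag{5.4}$$
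This also holds with the supremum over $s$ inside the norms.

Put $V=(\beta,F)$. Since $y$ and $\omega_1$ have zero covariation, the Itô form of the equation is
$$d(x-\omega_1,\,z)=y\,V(q)\,d\omega_1+\tfrac{\varepsilon^2}2\,y\,(XV)(q)\,ds.\tag{5.5}$$
Standard estimates for equations depending smoothly on a parameter give $q=\mathcal O(1)$. Then (5.4) and (5.5) give $(x-\omega_1,z)=\mathcal O(\varepsilon^{3/2})$, and hence $q_s-\gamma(s)=\mathcal O(\varepsilon)$.

We also have $\sup|Z|\le2\varepsilon\sup|W_2|$. So, for each $R$, condition 2 of Lemma 6 holds with probability tending to one.

Insert $V(q_s)=V(\gamma(s))+\mathcal O(\varepsilon)$ in (5.5). Using (5.3) and (5.4), we get
$$\big(x_\ell-\omega_1(\ell),\,z_\ell\big)=\int\Big(Z+f\chi+\varepsilon^2\sum_j\xi_{j+2}\varphi_j\Big)V(\gamma(s))\,ds+\mathcal O(\varepsilon^{5/2}).\tag{5.6}$$
The contribution of $Z+f\chi$ does not depend on $\xi$. It is $\mathcal O(\varepsilon^2)$, by (5.1) and $\|f\|_1\le C\varepsilon^2$.

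The coordinate $z_1$ requires more precision. By (2.3), we have $F_1(q_s)=a(s)y+\mathcal O(\varepsilon m)$ and $XF_1(q_s)=\mathcal O(m)$. Therefore
$$z_1(\ell)=\int ay^2(1+g)\,ds+\varepsilon\int ay^2\,dW_1+\mathcal O(\varepsilon^4).$$
Expand $y^2=(Z+f+e)^2$. By (5.1) and (5.3), each of the following is $\mathcal O(\varepsilon^4)$:

- every term of the first integral that contains $e$;
- the terms $\int aZ^2g$, $\ \int afZ(u_1-\chi)$ and $\varepsilon\xi_1\int af^2$;
- the term $\varepsilon\int a(y^2-f^2)\,dW_1$, since $y^2-f^2=\mathcal O(\varepsilon^{3/2}m)$.

Moreover $|a(s)-1|\le C(|s-s_0|+\varepsilon|\log\varepsilon|)$. So replacing $a$ by $1$ in the remaining terms containing $f$ costs $\mathcal O(\varepsilon^4|\log\varepsilon|)$. With (5.2), we obtain
$$z_1(\ell)=\int aZ^2ds-\frac{H^3}3+\mathcal I-\frac43H^3\varepsilon^{1/2}\xi_3+\mathcal O(\varepsilon^4|\log\varepsilon|),\tag{5.7}$$
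where
$$\mathcal I=2\int f\chi Z\,ds+\varepsilon\int f^2dW_1=\mathcal O(\varepsilon^{7/2})$$
does not depend on $\xi$.

Finally,
$$\omega_1(\ell)-\ell=\ell\varepsilon\xi_1-2H+\varepsilon W_1(\ell)+\mathcal O(\varepsilon^{3/2}),\qquad y_\ell=Z_\ell+\varepsilon^{3/2}\xi_2+\mathcal O(\varepsilon^6).$$
Take
$$A=\operatorname{diag}\big(\ell\varepsilon,\ \varepsilon^{3/2},\ -\tfrac43H^3\varepsilon^{1/2},\ \varepsilon^2,\dots,\varepsilon^2\big).$$
The last two formulas, together with (5.1), (5.6) and (5.7), show that
$$\Theta(\xi)=\xi+N_\varepsilon+\mathcal O(\varepsilon^{1/2}|\log\varepsilon|).$$
Here $N_\varepsilon$ does not depend on $\xi$ and is bounded in $L^2$, uniformly in $\varepsilon$. For a fixed large $R$ and all small $\varepsilon$, condition 1 of Lemma 6 therefore holds with probability at least $0.9$.

### The cost

Since $u=\mathcal O(1)$, we have $\varepsilon^2\Lambda=\mathcal A_1+\mathcal A_2+\mathcal O(\varepsilon^2)$, where
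$$\mathcal A_i=\tfrac12\int u_i^2\,ds+\varepsilon\int u_i\,dW_i .$$

By (5.6), $\omega_1(\ell)=x_\ell+\mathcal O(\varepsilon^2)$. With (5.2), this gives
$$\begin{aligned}\mathcal A_1&=\omega_1(\ell)-\tfrac\ell2+\tfrac12\int g^2+\varepsilon\int g\,dW_1\\&=x_\ell-\tfrac\ell2+\tfrac43H+\mu\Big(\tfrac43H^3\varepsilon^{1/2}\xi_3-\varepsilon\int f^2dW_1\Big)+\mathcal O(\varepsilon^2).\end{aligned}$$

Substituting $\varepsilon\,dW_2=dZ+kZ\,ds$ gives
$$\mathcal A_2=\tfrac12\int(\dot f+\dot e)^2+\int(\dot f+\dot e)\,dZ-\int kZ\,dZ-\tfrac12\int k^2Z^2 .$$
We evaluate the four terms up to $\mathcal O(\varepsilon^2)$.

- The first is $\frac23H$, by (5.2) and (5.3).
- In the second, $\int\dot e\,dZ=\varepsilon\int\dot e\,dW_2-\int\dot ekZ=\mathcal O(\varepsilon^2)$ by (5.1). Integration by parts turns $\int\dot f\,dZ$ into $-\int\ddot fZ=-2\mu\int f\chi Z$.
- The third is $\frac{\varepsilon^2}2\int k=\varepsilon^2J/H$, by Itô's formula for $kZ^2$.
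- The fourth is exactly $-\mu\int aZ^2$.

Add $\mathcal A_1$ and $\mathcal A_2$, and substitute (5.7). All fluctuations of order $\varepsilon^{3/2}$ combine into the endpoint:
$$\varepsilon^2\Lambda=x_\ell-\frac\ell2-\mu\,z_1(\ell)+\frac43H+\frac{\varepsilon^2J}{H}+\mathcal O(\varepsilon^2|\log\varepsilon|).$$

At a zero of $\Theta$ we have $x_\ell=\ell$ and $z_1(\ell)=0$. The remainder is controlled uniformly in $|\xi|\le R$. By (1.2) and Markov's inequality, condition 3 holds with probability at least $0.9$ for
$$\Lambda_0=\frac{\ell}{2\varepsilon^2}+\frac S\varepsilon+C|\log\varepsilon| .$$
Since $|\det A|\asymp\varepsilon^{2n}$, Lemma 6 gives the lower bound in (1.1). This completes the proof of Theorem 1. ∎

## 6. Proofs of Corollary 2 and Theorem 3

**Proof of Corollary 2.** Since $D$ is bracket generating, $\dim D^2=3$ on a dense open set. As $n\ge4$, the distribution $D^2$ is not involutive on any nonempty open subset of that set. Hence the points where $D^3\ne D^2$ are dense.

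By [LS], every covector in $(D^2)^\perp\setminus(D^3)^\perp$ lies on a regular abnormal lift, and sufficiently short arcs of its projection are unique minimizers. Short arcs are also non-conjugate. Apply the upper bound of Theorem 1. ∎

**Proof of Theorem 3.** The use of the Hessian below follows the approach of Agrachev and Lee [AL] to Lipschitz regularity of the distance.

Let $E$ be the endpoint map on bounded controls, and let $\bar u$ be the control of the given minimizer $\gamma$. Put $\mathcal L=DE(\bar u)$ and $\mathcal B=\frac12D^2E(\bar u)$. Choose coordinates in which $\mathbb R^n=\operatorname{Im}\mathcal L\oplus\mathbb R^k$, and let $\pi$ be the projection onto $\mathbb R^k$. The absence of Goh lifts has two classical consequences.

- The minimizer is normal, because a strictly abnormal minimizer has a Goh lift [AS2]. Thus $\bar u=\mathcal L^*\lambda_1$ for some covector $\lambda_1$. In particular $\gamma$ is a smooth embedded arc, and lies in a chart $\Omega$ as in Section 4.
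- Every nonzero scalar projection of $\pi\mathcal B|_{\ker\mathcal L}$ has infinite index, so this quadratic map has a regular zero [ASa, Chapter 20]. That is, there is $v\in\ker\mathcal L$ with $\pi\mathcal B(v,v)=0$ such that $\pi\mathcal B(v,\cdot)$ maps $\ker\mathcal L$ onto $\mathbb R^k$. If $k=0$, take $v=0$.

It follows that $w\mapsto(\mathcal Lw,\,2\pi\mathcal B(v,w))$ maps onto $\mathbb R^n$. Let $v_1,\dots,v_n$ be preimages of the standard basis. For a constant $T\ge1$, use the controls
$$u^\xi=\bar u+\varepsilon h,\qquad h=Tv+\sum_i\xi_iv_i .$$

Taylor expansion of the stochastic equation in $\varepsilon$, as in [BA], gives
$$q_\ell^\xi=q_1+\varepsilon\,\mathcal L(h+\dot W)+\varepsilon^2\big(\mathcal B(h,h)+\mathcal B_1(h)+\mathcal B_0\big)+\mathcal O_T(\varepsilon^3).$$
Here $\mathcal L\dot W$ is a Wiener integral with values in $\operatorname{Im}\mathcal L$. The random vector $\mathcal B_1(h)$ is linear in $h$, and $\mathcal B_0$ does not depend on $h$. All three have finite moments. The subscript $T$ indicates that the constants may depend on $T$.

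Take $A=\operatorname{diag}(\varepsilon I_{n-k},\,T\varepsilon^2I_k)$. Then
$$\Theta(\xi)=\xi+\big(\mathcal L\dot W,\ \pi\mathcal B_1(v)\big)+\mathcal O(1/T)+\mathcal O_T(\varepsilon).$$
Choose $R$ large, then $T$ large, then $\varepsilon$ small. Conditions 1 and 2 of Lemma 6 hold with probability at least $0.9$.

Since $\bar u=\mathcal L^*\lambda_1$,
$$\varepsilon^2\Lambda=\tfrac\ell2+\varepsilon\,\lambda_1\cdot\mathcal L(h+\dot W)+\mathcal O_T(\varepsilon^2)=\tfrac\ell2+\lambda_1\cdot(q_\ell^\xi-q_1)+\mathcal O_T(\varepsilon^2).$$
So condition 3 holds with probability at least $0.9$ for $\Lambda_0=\ell/2\varepsilon^2+C$. Since $\det A\asymp\varepsilon^{n+k}$, Lemma 6 gives the stated lower bound.

The logarithmic formula follows from the general upper bound recalled in the introduction. If $D^2=TM$, no curve has a Goh lift. ∎
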